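\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{theorem}{Theorem}

\newcommand{\V}{\mathcal{V}}
\newcommand{\env}{\operatorname{env}}
\newcommand{\cert}{\operatorname{cert}}
\newcommand{\capp}{\operatorname{cap}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\pll}{(\log\log n)^{O(1)}}

\begin{document}

\title{Deletion in power diagrams and three-dimensional convex hulls\\
in nearly $\log^2 n$ time, with optimal queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In a power diagram or a farthest-site diagram a site may have an empty region,
and a single deletion can uncover many such hidden sites.
Searching in these diagrams under insertions and deletions amounts to
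maintaining the convex hull of an arbitrary point set in three dimensions.
For every fixed $\varepsilon>0$, we give a data structure for this problem with
optimal $O(\log n)$ worst-case query time, $O(\log^{1+\varepsilon}n)$ expected
amortized insertion time, and $O(\log^{2+\varepsilon}n)$ expected amortized
deletion time.
Chan's structure takes $O(\log^2 n)$, $O(\log^2 n)$ and $O(\log^4 n)$ time for
these operations; Wang recently lowered the last bound to
$O(\log^3 n\log\log n)$ at the cost of slower queries.
Our main tool is a random \emph{thinning} process. It certifies the status of
most sites by a few other sites, in such a way that every fixed site appears
in only a few certificates in expectation.
As an application, the convex layers of $n$ points in space can be computed in
expected time $O(n\log^2 n\,\pll)$.

\paragraph{Keywords:}
power diagram; site deletion; dynamic convex hull; lower envelope;
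randomized data structure; convex layers.
\end{abstract}

\section{Introduction}\label{sec:intro}

A Voronoi diagram records which site is nearest to each point of the plane, and
keeping this information current when a site disappears is one of the basic
problems of the area~\cite{AKL13}.
A point site can be deleted in time linear in the number of its neighbors, by
the algorithms of Aggarwal et al.~\cite{AGSS89} and Chew~\cite{Chew90}.
Junginger and Papadopoulou~\cite{JP} obtained the same bound, in expectation,
for abstract Voronoi diagrams.

These results leave two difficulties.
First, a site can have $\Theta(n)$ neighbors, and this can happen at every
deletion of a long sequence. Even insertions alone can force
$\Omega(\sqrt n)$ changes per update~\cite{ABIL17}.
Fast updates are thus possible only if the diagram is kept implicitly.
Second, the results assume that every site has a non-empty region. For
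instance, \cite{JP} covers power diagrams only for non-enclosing circles.
Without this assumption, the region of a deleted site may be taken over by
sites that were not in the diagram at all.
In this paper we address both difficulties for diagrams with straight
bisectors.

\paragraph{Diagrams with hidden sites.}
A power diagram is the projection of the lower envelope of a set of planes in
$\mathbb R^3$, and every set of non-vertical planes arises in this way.
Nearest-site and farthest-site diagrams of points are special cases.
The \emph{dynamic lower envelope problem} asks to maintain $n$ planes under
insertions and deletions, so that the lowest plane over a query point can be
found. By duality, this is the problem of finding the extreme point of a
dynamic three-dimensional point set in a query direction.

Agarwal and Matou\v sek~\cite{AM95} obtained $O(\log n)$ query time with
$O(n^\varepsilon)$ update time.
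Chan~\cite{Chan10} gave the first polylogarithmic solution, with
$O(\log^6 n)$ time per deletion. It was refined by Kaplan et
al.~\cite{KMRSS20}, by Chan~\cite{Chan20}, and by Wang~\cite{Wang26}.
For unweighted points and insertions only, Iacono and Nekrich~\cite{IN25}
reached $O(\log n)$ query time with polylogarithmic updates.
The amortized bounds compare as follows; those of this paper hold in
expectation.

\begin{center}
\begin{tabular}{l|lll}
 & query & insertion & deletion\\ \hline
Chan~\cite{Chan20} & $\log^2 n$ & $\log^2 n$ & $\log^4 n$\\
Wang~\cite{Wang26} & $\log^3 n/\log\log n$ & $\log^2 n$ & $\log^3 n\log\log n$\\
Iacono, Nekrich~\cite{IN25} (points) & $\log n$ & $\log^{1+\varepsilon}n$ & not supported\\
this paper & $\log n$ & $\log^{1+\varepsilon}n$ & $\log^{2+\varepsilon}n$\\
this paper & $\log n\log\log n$ & $\log n\,\pll$ & $\log^2 n\,\pll$
\end{tabular}
\end{center}

\paragraph{Our results.}
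The last two rows are the cases $\beta=\log^{\varepsilon/5}n$ and $\beta=2$ of
our main theorem. It makes no assumption of convex position.

\begin{theorem}\label{thm:main}
Let $2\le\beta\le\log n$. A set of $n$ planes in $\mathbb R^3$ can be
maintained so that the lowest plane over a query point is found in worst-case
time $O(\log n\log\log n/\log\beta)$. The expected amortized time is
$O(\beta^2\log n\,\pll)$ for an insertion and $O(\beta^4\log^2 n\,\pll)$ for a
deletion.
\end{theorem}

Like Chan, we use the logarithmic method~\cite{BS80}, pass troublesome sites
to smaller levels, and answer a deletion by reinserting other sites.
In his structure a deletion causes $O(\log^2 n)$ reinsertions, each of cost
$O(\log^2 n)$. We reduce both factors to nearly $\log n$.

For the first factor, each site gets a few \emph{guards}, which either confine
its region or prove that it is hidden. The site is reinserted only when a guard
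is deleted. Thinning (Section~\ref{sec:thin}) ensures that any fixed site
guards few others in expectation. It is in the spirit of iterative
reweighting~\cite{Clarkson95}.

For the second factor, a level must be rebuilt without locating each site from
scratch. Linear-time merging of convex hulls does not help here, because it
says nothing about the hidden sites. Instead, each site remembers a path from
an earlier randomized incremental search~\cite{CS89}, and we pay only for
progress beyond that path (Section~\ref{sec:time}). We learn shortcuts from a
sample, as self-improving algorithms do~\cite{ACCLMS11}.

For the queries we extend an idea of Iacono and Nekrich~\cite{IN25}: search the
levels from small to large, and resume in each level at the resolution already
reached. Making this work under deletions costs many logarithms per update
(Section~\ref{sec:search}). We therefore apply it only to a sparse set of
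auxiliary planes, obtained from planar separators. Separators were used in a
related way in~\cite{AHL90,IN25}.

\section{Preliminaries}\label{sec:prelim}

A \emph{plane} is an affine function on $\mathbb R^2$, and a \emph{site} is an
input plane. We work on the real RAM, inside a closed triangle $D$ that contains
all query points; the size of $D$ may be symbolic. Logarithms have base~2.

For a finite set $A$ of planes let $\env A$ be its pointwise minimum. We put
$\env\emptyset=\top$, a constant above all other planes. The plane $\top$ is
never deleted and is not counted as a guard.
The \emph{diagram} $\V(A)$ is the subdivision of $D$ into the convex faces on
which one plane is lowest. Its graph includes the vertices and edges on
$\partial D$. We identify a vertex $v$ with the point $(v,\env A(v))$.

We assume general position: no site passes through a vertex of a diagram of
other sites, and a query point lies on none of the lines with which it is
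compared. Both can be arranged by symbolic perturbation. Every vertex then has
at most three incident edges and faces. We triangulate each face in zigzag
fashion into \emph{cells}, so that every vertex is incident to at most nine
cells. The \emph{ceiling} of a cell is the plane of its face.

The update sequence is independent of our random bits. Since answers depend
only on the current sites, this covers updates chosen in response to answers.
A site that is deleted and inserted again counts as a new site.

\begin{definition}
A plane $f$ \emph{conflicts} with a point $(q,z)$ if $f(q)<z$. Let $C(f,A)$ be
the set of vertices of $\V(A)$ in conflict with $f$. We call $f$ \emph{hidden}
by $A$ if $C(f,A)=\emptyset$.
The \emph{certificate} $\cert(f,A)$ consists of the planes whose faces are
incident to a vertex of $C(f,A)$. If $f$ is hidden, it consists of the planes
whose faces are incident to the lexicographically first vertex maximizing
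$\env A-f$. The \emph{cap} of $f$ is
\[\capp(f,A)=\{(q,z): q\in D,\ f(q)<z\le\env A(q)\}.\]
We say that $f$ \emph{meets} a cell if it conflicts with one of its vertices.
\end{definition}

\begin{lemma}\label{lem:cert}
\begin{enumerate}[(a)]\itemsep=0pt
\item $C(f,A)$ is connected in the graph of $\V(A)$. If it is non-empty, every
vertex on $f$ has a neighbor in $C(f,A)$.
\item If $f(q)<\env A(q)$, then $f$ meets every cell containing $q$.
\item $\capp(f,\cert(f,A))=\capp(f,A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\env A-f$ is concave. So every vertex that does not maximize it
has a neighbor of larger value, and the maximizing vertices are connected. This
gives (a). The function is affine on each cell, which gives (b).

For (c), let $B=\cert(f,A)$. If $f$ is hidden, then $\env B-f$ has a local,
hence global, maximum of value at most $0$, and both caps are empty.
Otherwise let $f(q)<\env B(q)$ and $v\in C(f,A)$. By concavity, $f<\env B$ on
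the segment $vq$. The set of points of $vq$ where $\env A=\env B$ is closed and
contains $v$. It is also open, since by (b) all faces containing such a point
belong to planes of $B$. Hence $\env A(q)=\env B(q)$.
\end{proof}

A \emph{$p$-sample} contains each element independently with probability $p$.
We use the following known results.

\begin{enumerate}[(K1)]\itemsep=0pt
\item Let $R$ be a $p$-sample of a set $A$ of at most $n$ sites. The expected
number of conflicts between $A$ and the vertices of $\V(R)$ is $O(|A|)$.
With high probability, every point on or below $\env R$ conflicts with
$O(p^{-1}\log n)$ sites of $A$~\cite{CS89,HW87}. Here ``high probability''
means $1-n^{-a}$ for any desired constant $a$.
\item Among $m$ points in $\mathbb R^3$, not necessarily distinct, the set of
points in conflict with a plane takes $O(mk^2)$ different values of size at
most $k$~\cite{CS89}.
\item Lowest-plane queries, insertions and deletions can be supported in
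polylogarithmic amortized time~\cite{Chan10,Chan20}. By deleting and
reinserting, one can report the planes below a point in polylogarithmic time
each. By parametric search, ray shooting and linear programming below the
envelope take polylogarithmic time as well~\cite{Chan10,Mat93}.
\item In a planar graph with $m$ vertices one can find, in $O(m\log m)$ time,
$O(m/\sqrt t)$ vertices whose removal leaves components of size at most
$t$~\cite{Fred87}.
\item Point location among $m$ triangles in the plane, or in an arrangement of
$m$ planes in space, takes $O(\log m)$ time after $m^{O(1)}$
preprocessing~\cite{Kirk83,Chaz93}.
\end{enumerate}

We will remove elements from a sample in a way that depends on the sample. The
next lemma shows that this spoils it only for a proportional part of the input.

\begin{lemma}\label{lem:mark}
Let $X$ be a set of objects, each carrying some planes, with at most $N\ge16$
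planes in total. For a point $v$, let $H(v)$ be the set of objects carrying a
plane in conflict with $v$. Let $U$ be a $1/r$-sample of $X$. There is
$K_0=O(\log N)$ such that the following holds with probability $1-N^{-10}$.
For every $Y\subseteq U$ there is a set $Z\subseteq X$ of \emph{marked} objects,
$|Z|\le4r|Y|$, such that for all points $v$,
\[|H(v)\setminus Z|\le 4r\,|(H(v)\cap U)\setminus Y|+K_0r.\]
\end{lemma}

\begin{proof}
There are at most $N^4$ distinct sets $H(v)$. By the Chernoff bound, a union $Z$
of $j$ of them with $|Z|>jK_0r$ has $|Z\cap U|<|Z|/(2r)$ with probability at
most $e^{-jK_0/8}$. For suitable $K_0$, with probability $1-N^{-10}$ this
happens for no such union.

Given $Y$, start with $Z=\emptyset$ and add $H(v)$ to $Z$ as long as some $v$
violates the inequality. Each step adds more than $K_0r$ objects, of which less
than a $1/(4r)$ fraction lie in $U\setminus Y$. At the end,
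$|Y|\ge|Z|/(2r)-|Z|/(4r)$.
\end{proof}

\section{Problem formulation, definitions and properties}\label{sec:tools}

By Lemma~\ref{lem:cert}(c), a site can be lowest only inside its cap, as long
as the planes of its certificate are present. Our task is to choose
certificates so that one deletion destroys few of them, and to rebuild those
that are destroyed. We describe a tool for each part.

\subsection{Thinning}\label{sec:thin}

Let $X$ be a non-empty set of \emph{clients}, and let $A_0$ be a set of planes
with weights $\omega(h)\ge1$. A \emph{rule} assigns to each client $x$ and each
$A\subseteq A_0$ a possibly random set $\Gamma(x,A)\subseteq A$ of at most $a$
planes.

\begin{definition}
A \emph{probe} picks $x\in X$ uniformly, evaluates $\Gamma(x,A)$ with fresh
random bits, and removes each $h\in\Gamma(x,A)$ from $A$ with probability
$1/\omega(h)$. To \emph{thin} $A_0$ with parameter $T$, pick $j$ uniformly from
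$\{0,\dots,T-1\}$ and perform $j$ probes, starting with $A=A_0$. The resulting
set $A$ is the \emph{pool}. The \emph{load} of $h$ is the number of clients $x$
with $h\in\Gamma(x,A)$, where the rule is evaluated anew for the pool. These
last evaluations may share their random bits.
\end{definition}

The random stopping time is essential. There are inputs in which one site
is adjacent to all others, and removing it only passes this role to the next
site. We cannot avoid such a site, but we can make it unpredictable.

\begin{lemma}\label{lem:thin}
Every $h\in A_0$ has expected load at most $\omega(h)|X|/T$. At most $a(T-1)$
planes are removed, and their expected total weight is at most $a(T-1)$.
\end{lemma}

\begin{proof}
Imagine that $T$ probes are performed. Let $\pi_j$ be the probability that $h$
is in the set evaluated by probe $j+1$. A plane is removed at most once, so
$\sum_j\pi_j/\omega(h)\le1$. The expected load is $|X|\sum_j\pi_j/T$.
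Each probe removes at most $a$ planes, of expected total weight at most $a$.
\end{proof}

\subsection{Levels and evictions}\label{sec:levels}

We use the following form of the logarithmic method twice. Suppose that at most
$N$ objects are present at any time. Fix integers $\beta\ge2$ and $n_0,F\ge1$.
Put $n_i=n_0\beta^i$, and let $L\ge1$ be minimal with $n_L\ge N$.
Each present object is a \emph{resident} of one of the levels $0,\dots,L$, or
waits in a queue. To \emph{build} level $i\ge1$ on a set $X$ means to construct
a structure that keeps some objects of $X$ as residents and \emph{returns} the
others. A build must return at most $n_{i-1}$ objects. To \emph{evict} a
resident means to move it to the queue. A build may evict residents of higher
levels.

A \emph{tick} moves one object from the queue, if there is one, to level $0$,
and increments a clock. Let $i\le L$ be maximal such that $n_{i-1}$ divides the
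clock. If such an $i\ge1$ exists, the tick discards the structures of levels
$1,\dots,i$ and builds level $i$ on all residents of levels $0,\dots,i$. It then
builds level $i-1$ on the returned objects, and so on. What level $1$ returns
goes to level $0$.

Thus level $i$ is built once every $n_{i-1}$ ticks, and its structure is
discarded whenever a higher one is. Levels $0,\dots,i$ hold at most $2n_i$
objects. For $i<L$ this is because they receive at most $n_i$ objects from the
last build of level $i+1$, and at most $n_i$ objects afterwards.

An insertion puts the object in the queue and ticks until the queue is empty.
The deletion of an object $y$ has five steps. A structure is called \emph{old}
if it was built before the deletion started.
\begin{enumerate}\itemsep=0pt
\item Remove $y$ from its level. From now on $y$ is not present.
\item Perform $F$ ticks.
\item Each old structure still in place may request more ticks. Perform them all.
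\item Each old structure still in place may evict some of its residents.
\item Tick until the queue is empty.
\end{enumerate}
Because of step~2, a structure of level $i$ takes part in steps~3 and~4 only for
the first $n_{i-1}/F$ deletions that start after its build. The objects deleted
by these operations do not depend on the random bits of the build.

The \emph{debt} of a structure is the number of evictions made by its build,
plus the ticks it requests, plus the evictions it makes in step~4.

\begin{lemma}\label{lem:ticks}
Suppose that every structure of level $i$ has expected debt at most
$n_{i-1}/(2L)$, conditioned on the history before its build. Then $I$ insertions
and $J$ deletions cause at most $2(I+FJ)$ ticks in expectation.
\end{lemma}

\begin{proof}
Fix an integer $z$, and let $\xi$ be the minimum of $z$ and the number of ticks.
Each tick belongs to step~2, was requested, or moves an inserted or evicted
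object. So $\xi$ is at most $I+FJ$ plus the debts of the structures built during
the first $\xi$ ticks. At most $\xi/n_{i-1}$ of these have level $i$, and
whether a build takes place is determined by the history before it. Hence
$\E\xi\le I+FJ+\E\xi/2$. Now let $z\to\infty$.
\end{proof}

\section{Searching in logarithmic time}\label{sec:search}

In this section we obtain the optimal query time, and we ignore the exponent of
the logarithm in the update time. We need the result in a slightly general form.

\begin{definition}
An \emph{item} $x$ consists of a plane $f_x$ and a non-empty set $G_x$ of at most
$\lambda$ sites, its \emph{guards}. A set of items has \emph{ply} $\lambda$ if no
point lies in $\capp(f_x,G_x)$ for more than $\lambda$ of them. An item $x$ is
\emph{active} at $q$ if $f_x(q)<g(q)$ for every guard $g$ of every present item.
\end{definition}

Guards of different items are treated as distinct copies, even if they are the
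same site. Among equal planes in a set, the face belongs to the copy of smallest
index. We speak of conflicts and certificates of $x$ when we mean those of
$f_x$.

\begin{theorem}\label{thm:search}
Let $N\ge16$ and $\Lambda=\lambda\log N$. Suppose that at all times at most $N$
items are present, and that they have ply $\lambda$. We can maintain a family of
lists, each holding $\Lambda^{O(1)}$ present items, with the following property.
Given $q$, we find in worst-case time $O(\log(\lambda N))$ a collection of
$O(1+\log N/\log\Lambda)$ disjoint lists that together contain all items active
at $q$. The expected amortized update time is $\Lambda^{O(1)}$. This includes
recomputing, for each list that changes, any attached structure that takes
$\Lambda^{O(1)}$ time to build.
\end{theorem}

We defer the proof to the end of the section and first note a special case.

\begin{corollary}\label{cor:small}
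A set of at most $N$ sites can be maintained with $O(\log N)$ worst-case query
time and $\log^{O(1)}N$ expected amortized update time.
\end{corollary}

\begin{proof}
Represent a site $h$ by the item $(h-\delta,\{h\})$, for a symbolic small
$\delta>0$. The ply is $3$ by general position, and the lowest site at $q$ is
active. Attach to each list a point location structure for the diagram of its
sites. It answers a query in $O(\log\log N)$ time.
\end{proof}

\subsection{Proving Theorem~\ref{thm:search}}

We use the levels of Section~\ref{sec:levels} with $\beta=\lceil\Lambda\rceil$
and $n_0=1$. Level $0$ is a single list. The parameters $c$ and $\theta$ will be
powers of $\Lambda$. In this subsection, $\Ot$ hides powers of $\Lambda$ whose
exponents do not depend on $c$ or $\theta$. Let $K=K_0+\lambda$, with $K_0$ from
Lemma~\ref{lem:mark} for $\lambda N$ planes.

\paragraph{Building level $i$.}
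Let $X$ be the input, so $|X|\le2\beta^i$. Put $r_m=\beta^{i-m}$ and
$O_0=\emptyset$. For each \emph{resolution} $m=1,\dots,i$ we construct two pools.
Both come from thinning with clients $X$ and $T=\lceil\beta^m/\theta\rceil$. The
rule is $\Gamma(x,A)=\cert(f_x,A)$ if $|C(f_x,A)|\le c$, and
$\Gamma(x,A)=\emptyset$ otherwise. No probes are made if $X$ is empty.

\begin{itemize}\itemsep=0pt
\item The \emph{own pool} $O_m$ starts from the guards of a $1/r_m$-sample of
$X$, with weight $1$. For $h\in O_m$, let $w(h)$ be $r_m$ plus the load of $h$.
\item The \emph{anchor pool} $P_m$ starts from the guards of a second,
independent $1/r_m$-sample, with weight $1$, together with all \emph{portals}.
A portal is a plane $h$ of the own pool of resolution $m$ of a higher level,
provided that its item is present and $h$ has not been retired. Its weight is
$w(h)/r_m\ge1$, where $w(h)$ is the value computed at its own level.
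\end{itemize}
A portal that is removed by the thinning is \emph{retired}. We then evict the
residents of its level that have it in their certificate for that own pool.
There are at most $w(h)$ of them.

Items are returned by three rules, applied in order.
\begin{enumerate}[(R1)]\itemsep=0pt
\item Return the items with more than $c$ conflicts in the diagram of some pool.
\item For $1\le m\le i$, return the items in conflict with a vertex of
$\V(O_m)$ that conflicts with more than $2Kr_m$ of the items passing (R1).
\item For $0\le m<i$, the \emph{$m$-type} of an item is the triple of its
conflict sets for $O_m$, $O_{m+1}$ and $P_{m+1}$. Return the items whose
$m$-type is shared by fewer than $r_m/\theta$ of the items passing (R1) and (R2).
\end{enumerate}
The attempt is rejected as soon as a sample of resolution $m$ has more than
$32L\beta^m$ items, or if more than $\beta^{i-1}$ items are returned. We repeat
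until an attempt is accepted, and only then carry out its retirements.

\begin{lemma}\label{lem:accept}
For suitable $c$ and $\theta$, an attempt is accepted with probability at least
$1/2$, and the retirements of a build cause at most $\beta^{i-1}/(8L)$ evictions
in expectation.
\end{lemma}

\begin{proof}
With probability at least $1/2$, no sample is too large and
Lemma~\ref{lem:mark} holds for all samples, each item carrying its guards.
Assume this. A pool of resolution $m$ then has $\Ot(\beta^m)$ planes.

Fix such a pool, and let $Y$ be the set of sampled items that lost a guard in
the thinning. Then $|Y|\le3c\beta^m/\theta$, so $|Z|\le12c\beta^i/\theta$. No
plane of the pool conflicts with a vertex $v$ of its diagram. Hence at most
$K_0r_m$ unmarked items have a guard in conflict with $v$. Any other unmarked
item in conflict with $v$ has $v$ in its cap. So $v$ conflicts with at most
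$Kr_m$ unmarked items.

It follows that (R1) returns $|Z|+\Ot(\beta^i/c)$ items for this pool. At a
vertex used in (R2), more than half of the items are marked, so (R2) returns at
most $2c|Z|$ items for this pool. By (K2) there are $\Ot(\beta^{m}c^2)$ different
$m$-types, so (R3) returns $\Ot(\beta^ic^2/\theta)$ items. The total is
$\Ot(\beta^i)(1/c+c^2/\theta)$. This is at most $\beta^{i-1}$ if we choose first
$c$ and then $\theta$ large enough.

By Lemma~\ref{lem:thin}, the expected sum of $w(h)$ over the portals removed in
an attempt is at most $3cL\beta^i/\theta$. Conditioning on acceptance at most
doubles this. Increase $\theta$ if necessary.
\end{proof}

For $m<i$, every cell $\sigma$ of $\V(O_m)$ gets a \emph{table}. It is a point
location structure on those cells of $\V(O_{m+1})$ and $\V(P_{m+1})$ that are met
by some resident meeting $\sigma$. At most $6Kr_m$ items passing (R1) and (R2)
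meet $\sigma$. By (R3), the residents among them have at most $6K\theta$ types.
The table therefore has at most $108Kc\theta$ cells and is searched in
$O(\log\Lambda)$ time.

Every cell of $\V(O_i)$ gets the list of the at most $6K$ residents that meet it.
A resident is in at most $9c$ lists.
Finally, each vertex of $\V(P_m)$ stores, for each higher level, a cell
containing it in that level's own diagram of resolution $m$.

To evaluate the rule we keep the current pool in the structure (K3). Linear
programming finds the vertex maximizing $\env A-f_x$. By
Lemma~\ref{lem:cert}(a), ray shooting along edges then finds $C(f_x,A)$, or more
than $c$ of its vertices. A build thus takes $\Lambda^{O(1)}\beta^i$ expected
time.

\paragraph{Deletions.}
For an item $y$, let $W_i(y)$ be the sum of $w(h)$ over all occurrences of guards
$h$ of $y$ in the own pools of level $i$. In step~3 of the deletion of $y$, level
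$i$ requests $F'W_i(y)$ ticks, where $F'=32\theta L$. In step~4 it evicts all
residents that have a guard of $y$ in one of their certificates.
This maintains the following invariant between updates.
\begin{itemize}
\item[($*$)] All certificates of residents consist of guards of present items.
Their certificates for own pools contain no retired plane.
\end{itemize}

We bound the debt of a structure of level $i$. By Lemma~\ref{lem:thin}, a plane
of weight $\omega$ has expected load at most $2\theta r_m\omega$. An item of $X$
is sampled with probability $1/r_m$. Allowing a factor $2$ for acceptance, a
fixed item $y$ therefore has $\E W_i(y)\le6L\lambda\theta$, and its sampled
guards have expected total load at most $8L\lambda\theta$. With
$F=8L(6F'+8)L\lambda\theta$, the first $\beta^{i-1}/F$ deletions contribute at
most $\beta^{i-1}/(8L)$ to the expected debt through these two quantities.

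The portals of $y$ have expected total load at most
$4\theta\sum_{j>i}W_j(y)$. The higher structures remain in place as long as ours
does, and they request $F'\sum_{j>i}W_j(y)$ ticks when $y$ is deleted. So the
deletions for which our structure reaches step~4 lie in the longest initial run
of deletions in which these requests total less than $\beta^{i-1}$. This run is
determined by the history before the build. Portals thus contribute at most
$4\theta\beta^{i-1}/F'=\beta^{i-1}/(8L)$.

Together with Lemma~\ref{lem:accept}, this verifies the hypothesis of
Lemma~\ref{lem:ticks}. The update time follows.

\paragraph{Queries.}
We visit the levels $i=1,\dots,L$ in order, skipping those not yet built. We
maintain a resolution $m$, initially $0$. When $m>0$ we also hold an
\emph{anchor} $\tau$. It is a cell containing $q$ in an anchor diagram of
resolution $m$, and its ceiling is $\top$ or a guard of a present item.

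On entering level $i$ we have $m<i$. If $m=0$, let $\Sigma=\{D\}$. Otherwise let
$\Sigma$ be the cells of this level's $\V(O_m)$ that are stored with the three
vertices of $\tau$. While $m<i$, do the following.
\begin{quote}
Search the tables of $\Sigma$ for the cells $\sigma'$ of $\V(O_{m+1})$ and
$\tau'$ of $\V(P_{m+1})$ that contain $q$. If one of them is not found, or if
the ceiling of $\tau'$ belongs to a deleted item, abandon the level. Otherwise
set $\Sigma=\{\sigma'\}$ and $\tau=\tau'$, and increment $m$.
\end{quote}
If $m$ reaches $i$, we output the list of $\sigma'$. We also output the list of
level $0$. Each iteration increments $m$ or ends a level, so there are at most
$2L$ iterations. The query time is $O(L\log\Lambda)=O(\log(\lambda N))$.

Let $x$ be a resident of level $i$ that is active at $q$. We claim that $x$
always meets a cell of $\Sigma$, and that level $i$ is not abandoned. This puts
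$x$ in the output list.

Consider the moment we enter the level. The claim is clear if $m=0$. Otherwise,
$f_x$ is below the ceiling of $\tau$ at $q$, so it conflicts with a vertex $v$ of
$\tau$. The anchor belongs to a lower level, which was built after level $i$.
By~($*$), the planes of $\cert(f_x,O_m)$ were portals in that build and were not
removed. So $v$ is on or below all of them, that is,
$v\in\capp(f_x,\cert(f_x,O_m))$. By Lemma~\ref{lem:cert}(c) and~(b), $x$ meets the
cell stored with $v$.

Now consider an iteration. By~($*$), $f_x(q)$ is below the certificates of $x$
for $O_{m+1}$ and $P_{m+1}$. By Lemma~\ref{lem:cert}, $x$ meets $\sigma'$ and
$\tau'$. Hence both cells are in the table of a cell of $\Sigma$. The ceiling of
$\tau'$ is in the certificate of $x$, so it is not deleted. This proves the claim
and Theorem~\ref{thm:search}.\qed

\section{A randomized algorithm for deleting sites}\label{sec:main}

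We now prove Theorem~\ref{thm:main}. We may assume that $n$ is a large fixed
bound on the number of sites, by rebuilding everything whenever that number
changes by a constant factor. We may also assume that $\beta$ is a power of two.
Put
\[c=c_0\beta,\qquad c'=\log^3n,\qquad t=\log^6n,\]
where $c_0$ is a large constant. Three more parameters $y$, $s$ and $r$ are
powers of two of size $\log^{\Theta(1)}n$. They are chosen in this order, each
with a sufficiently large exponent. From now on, $\Ot$ hides powers of $\log n$
whose exponents do not depend on $y$, $s$ or $r$.

We use the levels of Section~\ref{sec:levels} with base $\beta$ and $n_0=r^3$.
The objects are the sites, and $L=O(\log n/\log\beta)$. Level $0$ is stored in the
structure of Corollary~\ref{cor:small}.

\subsection{Choosing the guards}

Consider a build of level $i$ on a set $X$ with $|X|\le2n_i$. Let $U$ be a
$1/r$-sample of $X$. The \emph{clients} are the sites of $X\setminus U$. Put
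$M=\log(n_i/r^2)$ and $p_m=r2^m/n_i$.
A \emph{chain} for $A\subseteq U$ consists of independent $p_m$-samples $R_m$ of
$A$, for $m=1,\dots,M$. We write $A_m=R_1\cup\dots\cup R_m$ and $A_0=\emptyset$.

\begin{definition}\label{def:descent}
The \emph{descent} of a client $f$ along a chain starts at depth $0$. At depth
$m<M$, let $B$ consist of $\cert(f,A_m)$ and the planes of $R_{m+1}$ that conflict
with some point of $\capp(f,A_m)$.
\begin{itemize}\itemsep=0pt
\item If $B$ hides $f$, then $f$ stops as a \emph{hidden} client, with guards
$\cert(f,B)$.
\item If $|C(f,B)|>c'$, then $f$ \emph{fails}.
\item Otherwise $f$ proceeds to depth $m+1$.
\end{itemize}
A client at depth $M$ is \emph{visible}, with guards $\cert(f,A_M)$, if
$|C(f,A_M)|\le c$. Otherwise it fails. A client that fails has no guards.
\end{definition}

By Lemma~\ref{lem:cert}(c), $\capp(f,B)=\capp(f,A_{m+1})$. Hence
$C(f,B)=C(f,A_{m+1})$, and if this set is non-empty the two certificates agree.
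A descent thus depends only on the sampled planes that cut its successive caps.

Let $\Gamma(f,A)$ be the set of guards of $f$ for a random chain for $A$. It has
at most $3c$ planes. We thin $U$ with this rule, with weights $1$ and
$T=\lceil n_{i-1}/(c_0cr)\rceil$. Let $A$ be the pool.

\begin{lemma}\label{lem:probe}
In $O(n_i)$ expected time we can run a process that agrees with this thinning
with high probability.
\end{lemma}

\begin{proof}
For each $m$, distribute $U$ at random into $1/p_m$ buckets. Store the pool
planes of each bucket in the structure (K3).

At depth $m$, a probe needs a $p_{m+1}$-sample of the pool planes that cut the
current cap. These are the planes in conflict with one of the $O(c')$ vertices
of the closure of the cap. Give each of the $1/p_{m+1}$ buckets $\log^5n$ slots,
and select each slot independently with probability $p_{m+1}$. For each bucket
with a selected slot, report its cutting planes, place them in its slots, and
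output those in selected slots. Abort the attempt if they do not fit. This takes
$\Ot(1)$ expected time. It gives an exact sample provided that no bucket,
inspected or not, has more than $\log^5n$ cutting planes.

The exact thinning process is independent of the buckets. In that process, by
(K1), with high probability every cap at depth $m$ is cut by
$O(c'p_{m+1}^{-1}\log n)$ pool planes. By the Chernoff bound, no bucket then ever
overflows, again with high probability. The two processes can be coupled to
agree until the first overflow. The total time is $\Ot(n_i/r)$.
\end{proof}

Loads and running times of an attempt are polynomial in $n$. Events of
probability $n^{-a}$ therefore do not affect our expectations, and we ignore
them below.

We now draw one new chain for $A$ and compute the descents of all clients along
it. Section~\ref{sec:time} explains how to do this quickly. The descents form the
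\emph{trace tree}. Its nodes of depth $m$ are the distinct sequences
$(C(f,A_0),\dots,C(f,A_m))$ of clients $f$ that reach depth $m$. A node of depth
$m$ is \emph{crowded} if more than $2^{-m}n_i\log^2n$ clients pass through it. The
\emph{trace} of a client is its path in the tree, cut off before the first
crowded node. We need not continue a descent beyond a crowded node.

Let $Q=A_M$. Apply (K4) to the graph of $\V(Q)$, and call the separating vertices
and the three corners of $D$ \emph{blocked}. The components that remain have at
most $t$ vertices and are called \emph{pockets}. By Lemma~\ref{lem:cert}(a), a
plane that is not hidden by $Q$ and conflicts with no blocked vertex has all its
conflicts in one pocket. We call it the pocket of that plane. The build returns
\begin{enumerate}[(i)]\itemsep=0pt
\item the sites of $U$, and the clients that fail;
\item the clients that pass through a crowded node;
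\item the visible clients in conflict with a blocked vertex;
\item the remaining visible clients of every pocket that has more than
$tr^2\log^2n$ of them.
\end{enumerate}
If this makes more than $n_{i-1}$ sites, the attempt is rejected and repeated.

\begin{lemma}\label{lem:load}
An attempt is accepted with probability at least $1/2$. In the accepted attempt,
every fixed site guards $O(\beta^2)$ residents in expectation.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:mark} with $Y=U\setminus A$. It marks
$|Z|\le12crT=O(n_{i-1}/c_0)$ sites, and $Z$ does not depend on the new chain. A
point in conflict with $x$ planes of $A$ conflicts with at most $4rx+O(r\log n)$
unmarked sites. For $m\ge1$, the set $A_m$ is a sample of $A$ of rate between
$p_m$ and $2p_m$, and $\V(A_m)$ has $O(2^m)$ vertices in expectation. So (K1)
gives two bounds.
\begin{itemize}\itemsep=0pt
\item The expected number of conflicts between unmarked sites and vertices of
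$\V(A_m)$ is $O(r\,\E|U|+2^mr\log n)=O(n_i)$.
\item With high probability, each vertex of $\V(A_m)$ conflicts with
$O(2^{-m}n_i\log n)$ unmarked sites.
\end{itemize}
By the first bound, $O(Mn_i/c'+n_i/c)$ unmarked clients fail in expectation.
By the second, more than half of the clients at a crowded node are marked. The
topmost crowded nodes have disjoint sets of clients, so (ii) returns at most
$2|Z|$ sites. Likewise, (iv) returns at most $2|Z|$ sites, since $2^{-M}n_i=r^2$.
The expected number of unmarked clients in (iii) is
$O((2^M/\sqrt t+1)r^2\log n)=O(n_i/\log^2n+r^2\log n)$. Finally,
$\E|U|\le2n_i/r$.

Recall that $n_{i-1}=n_i/\beta\ge r^3$ and $\beta\le\log n$. For large $c_0$, the
expected number of returned sites is thus at most $n_{i-1}/4$. Markov's
inequality gives the first claim.

A fixed site lies in $U$ with probability $1/r$. By Lemma~\ref{lem:thin}, its
expected load is at most $2n_i/(rT)=O(\beta^2)$. Acceptance at most doubles this.
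\end{proof}

The structure requests no ticks, and its build evicts nothing. In step~4 of the
deletion of a site $h$, it evicts the residents guarded by $h$. If $h$ has a face
in $\V(Q)$, it also blocks all vertices of that face; the pockets keep their
original meaning. A visible resident in conflict with one of these vertices is
guarded by $h$. Thus, between updates, all guards of residents are present, and
no visible resident conflicts with a blocked vertex.
By Lemma~\ref{lem:load}, we can apply Lemma~\ref{lem:ticks} with
\begin{equation}\label{eq:F}
F=O(\beta^2L).
\end{equation}

\subsection{Answering a query}

The visible residents of each pocket are stored in a structure from
Corollary~\ref{cor:small}. By (iv), it has query time $O(\log\log n)$ and update
time $\pll$. It remains to find the right pockets.

The \emph{floor} of a level is the least concave function on $D$ that is at least
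$\env Q$ at all blocked vertices. It equals $\env Q$ at these vertices. We keep
its graph triangulated, with corners at blocked vertices, and call the triangles
and their planes \emph{facets}. Every visible resident lies on or above the
floor. No facet conflicts with a blocked vertex, so every facet that is not
hidden by $Q$ has a pocket.

\begin{lemma}\label{lem:floor}
\begin{enumerate}[(a)]\itemsep=0pt
\item Let two planes conflict with no blocked vertex. If both are strictly below
$\env Q$ at a point $q$, then they have the same pocket.
\item At most $6t$ facets belong to any one pocket.
\item Blocking a vertex changes $O(t)$ facets and takes $\Ot(1)$ time.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Every convex combination of the two planes satisfies the same hypotheses, and
so has a pocket. A conflict persists under small changes of the combination.
Hence the pocket is locally constant, and therefore constant.

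(b) By Lemma~\ref{lem:cert}(a), each corner of such a facet is a neighbor of a
vertex of the pocket. There are at most $3t$ such neighbors, and the facets have
disjoint interiors.

(c) Blocking $u$ is one step of the incremental convex hull algorithm. The facets
in conflict with $u$ all belong to the pocket of $u$, and they are replaced by a
cone with apex $u$. By Lemma~\ref{lem:cert}(a), the conflicts of the new facets
lie in the same pocket.
\end{proof}

For each facet $f$ that is not hidden, in each level, we keep the item
$(f,\cert(f,Q))$ in one common structure from Theorem~\ref{thm:search}. Old facets
are deleted before new ones are inserted. An item has at most $3t$ guards.
Between updates they are all present, because its conflict vertices are not
blocked. By Lemma~\ref{lem:cert}(c) and Lemma~\ref{lem:floor}(a),(b), the ply is
at most $\lambda=6tL$. There are $O(n\log n)$ items. To each list we attach a
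point location structure that reports those of its facets whose triangles contain
a given point.

Given $q$, we obtain $O(\log n/\log\log n)$ lists and search each in
$O(\log\log n)$ time. The lists are disjoint, and each floor has one triangle
over $q$, so at most $L$ facets are reported in total. We query their pockets and
level $0$, and return the lowest site found.

\begin{lemma}\label{lem:query}
The query is correct and takes $O(\log n+L\log\log n)$ time.
\end{lemma}

\begin{proof}
The time bound is immediate. Let $h$ be the lowest site at $q$, and suppose that
it resides in level $i\ge1$. Its guards are present and different from $h$, so $h$
is strictly below all of them at $q$. By Lemma~\ref{lem:cert}(c), $h$ is not a
hidden client, and $h(q)<\env Q(q)$.

Let $f$ be the facet of level $i$ over $q$. Then $f(q)\le h(q)$. The plane $f$
passes through vertices of $\V(Q)$ and $h$ does not, so $f(q)<h(q)$ by general
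position. Thus $f$ is not hidden, and its item is active at $q$. It is reported,
and by Lemma~\ref{lem:floor}(a) its pocket is that of $h$.
\end{proof}

The initial floor is a convex hull of $O(|Q|+1)$ points, and each vertex is
blocked at most once. So a structure of level $i$ causes $O(t(|Q|+1))$ item
updates during its life. These updates do not depend on the random bits used in
Theorem~\ref{thm:search}. Their expected cost is $\Ot(n_i/r^2)=O(n_i)$.

\subsection{Time analysis of the descents}\label{sec:time}

Running every descent from depth $0$ would cost a logarithmic factor per site and
build. We show how to avoid this. Nothing in this subsection changes the outcome
of a descent.

\begin{lemma}\label{lem:step}
After $O(n_i)$ expected preprocessing time, one step of a descent takes
$O(\log\log n)$ time. Each node of the trace tree has $\Ot(1)$ children. Whether a
client passes through a given node is decided by the signs of $\Ot(1)$ affine
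functions of its three coefficients.
\end{lemma}

\begin{proof}
With high probability, each vertex of each $\V(A_m)$ conflicts with at most
$\log^2n$ planes of $R_{m+1}$. If not, we abort the attempt.
Consider a node of depth $m$ whose last conflict set is $C$. The vertices of the
closed cap of any of its clients lie on edges incident to $C$. So the set $B$ of
Definition~\ref{def:descent} is contained in a set $B^+$ of $\Ot(1)$ planes,
namely the planes incident to $C$ and those planes of $R_{m+1}$ that conflict
with a vertex of $C$ or with a neighbor of one.

Let $V^+$ be the set of all vertices of diagrams of subsets of $B^+$. Each is
determined by at most three planes, so $|V^+|=\Ot(1)$. For $v=(q,z)\in V^+$, the
margin $z-f(q)$ is affine in the coefficients of $f$. The set $B$, the set
$C(f,B)$ and the certificate are determined by the signs of these margins and of
their pairwise differences. When the node is first visited, we build the point
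location structure (K5) for the corresponding arrangement, in $\Ot(1)$ time.

A node of depth $m$ is a conflict set of size at most $(m+1)c'$ among the vertices
of $\V(A_0),\dots,\V(A_m)$. By (K2), the expected number of nodes is
$\Ot(2^M)=\Ot(n_i/r^2)$. This bounds the preprocessing time.

For the last claim, let $C$ be a non-empty conflict set. By
Lemma~\ref{lem:cert}(a), $C(f,A_m)=C$ holds exactly if $f$ conflicts with all of
$C$ and with no neighbor outside $C$.
\end{proof}

Each site may \emph{remember} one trace from an earlier attempt, as a pointer to
its last node. Every node stores an array of its ancestors. A site forgets its
trace when it is evicted. A trace that ends at depth $d$ in a tree of level $j$
has \emph{weight} $w=n_j/2^d\ge r^2$. Its last node is not crowded, so at most
$w\log^2n$ sites remember it.

\begin{definition}
The \emph{group} $G(f)$ of a site $f$ consists of the sites that remember a trace
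in the same tree as $f$ and lie in the same level, or in the same input of a
build. The \emph{knowledge} of $f$ is
\[\kappa(f)=\max\{0,\ \log(|G(f)|/w(f))\},\]
where $w(f)$ is the weight of its trace. It is $0$ if $f$ remembers no trace.
\end{definition}

\begin{lemma}\label{lem:jump}
Let $d(f)$ be the depth of the new trace of a client $f$. The descents of an
attempt can be computed in expected time
\[O\Big(n_i(\log\log n)^2+\log\log n\sum_f\max\{0,\,d(f)-\kappa(f)\}\Big).\]
\end{lemma}

\begin{proof}
We first let each client jump to a node on its path in the new tree. Clients
without a trace start at the root. Fix a group $G$ in the input.

\emph{Blocks.} Take a $1/s$-sample of $G$, and flag all nodes on the remembered
traces of the sample. Each client of $G$ finds the deepest flagged node on its
remembered trace by binary search, in $O(\log\log n)$ time. For each flagged node
we form two \emph{blocks} from the clients that found it: those whose remembered
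trace ends there, and the others. The expected number of blocks is $\Ot(|G|/s)$.

With high probability, at most $s\log^2n$ sites of $G$ pass through any unflagged
node. A block of the second kind then has $\Ot(s)$ clients, by the bound on the
number of children. In both cases, the block $\mathcal B$ of $f$ has size
$\Ot(w(f))$, and so
\begin{equation}\label{eq:block}
\log(|G|/|\mathcal B|)\ge\kappa(f)-O(\log\log n).
\end{equation}
If not even the root is flagged, then $\kappa(f)=O(\log\log n)$ for all $f\in G$,
and these clients start at the root of the new tree.

\emph{Jumps.} From each block draw $y$ clients uniformly and independently, and
run their complete descents in the new tree. By Lemma~\ref{lem:step}, membership
in all nodes on these $y$ paths is decided by one arrangement of $\Ot(y)$ planes.
Using (K5), each client of the block jumps in $O(\log\log n)$ time to the deepest
of these nodes that it passes through. The preprocessing costs
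$(y\log n)^{O(1)}$ per block. By the choice of $s$, this is $O(|G|)$ in total.

\emph{Most jumps are long.} Fix a depth $m$ and a power of two $x$. Consider the
blocks whose flagged node has depth $m$ and whose size is in $[x,2x)$. There are
at most $|G|/x$ of them. The \emph{target} of one of their clients is the last
node on its new path that has depth at most $\log(|G|/x)$.

We count the distinct pairs of a block and a target of depth $e$. Let $V$ consist
of all vertices in the conflict sets that define the flagged nodes of these
blocks, together with all vertices of $\V(A_0),\dots,\V(A_e)$. Then
$\E|V|=\Ot(|G|/x)$. A client of these blocks with a target of depth $e$ has at
most $c'$ conflicts in each of the old diagrams of depth at most $m$, and in each
of the new diagrams of depth at most $e$. So it conflicts with $\Ot(1)$ points of
$V$, and this conflict set determines its flagged node and its target. By (K2),
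summing over $e$, there are $\Ot(|G|/x)$ pairs in expectation.

Suppose that $k$ clients of a block $\mathcal B$ share a target. The expected
number of them whose jump falls short of it is at most
$k(1-k/|\mathcal B|)^y\le|\mathcal B|/y$. Summing over the pairs, and over the
$O(\log^2n)$ choices of $m$ and $x$, we find that $\Ot(|G|/y)$ clients fall short
in expectation. By the choice of $y$, even their complete descents take only
$O(|G|)$ steps.

\emph{Finishing.} We now advance the clients one depth at a time. The number of
clients that pass through a node is the number that step into it, plus the number
that jumped to it or to a descendant. The latter counts are summed in the tree
beforehand. So we recognize a crowded node on reaching its depth, and stop all
descents through it. By~\eqref{eq:block}, a client that reached its target takes
at most $O(\log\log n)+\max\{0,d(f)-\kappa(f)\}$ further steps.
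\end{proof}

After each attempt, accepted or not, every client with $d(f)>\kappa(f)$ replaces
its remembered trace by the new one. The other sites keep theirs. In particular,
a site that is hidden early in a descent does not lose what it knew.

\begin{lemma}\label{lem:potential}
The sum of $\max\{0,d(f)-\kappa(f)\}$ over all attempts and their clients is at
most $O(n_i)$ per attempt at level $i$, plus $O(\log n)$ per insertion, deletion
and eviction.
\end{lemma}

\begin{proof}
Let $\Phi$ be the sum of $\kappa(f)$ over all present sites. It is initially zero,
and it is never more than $\log n$ times the number of insertions. Merging groups
does not decrease $\Phi$. When a subset of $g'$ sites of a group of size $g$
becomes a group of its own, these sites lose at most $g'\log(g/g')\le g$ in
total. When a single site leaves by deletion or eviction, it loses at most
$\log n$, and the rest of its group loses $O(1)$ in total.

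Consider an attempt at level $i$. The sites that keep their traces lose
$O(n_i)$ in total. Suppose that $g'$ clients adopt new traces. They form one
group, and each now has knowledge at least $d(f)-\log(n_i/g')$. Since
$g'\log(n_i/g')\le n_i$, the potential rises by at least
$\sum_f\max\{0,d(f)-\kappa(f)\}-O(n_i)$. Separating the residents from the
returned sites splits each group in two, and costs another $O(n_i)$. Summing these
changes proves the lemma.
\end{proof}

We can now conclude.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The query bound follows from Lemma~\ref{lem:query}.

A build of level $i$ makes at most two attempts in expectation. Apart from the sum
in Lemma~\ref{lem:jump}, its expected cost is $O(n_i(\beta+\pll))$. This covers the
thinning, the descents, the lists of residents guarded by each site, and all
updates of its pocket structures and facets. Level $i$ is built once every
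$n_i/\beta$ ticks, so all levels together cost $O(\beta L(\beta+\pll))$ per tick.

Every insertion, deletion and eviction can be assigned its own tick, up to a
constant factor. By Lemma~\ref{lem:potential}, the omitted sums therefore add
$O(\beta\log n\log\log n)$ per tick. Hence a tick costs $O(\beta^2\log n\,\pll)$.
By Lemma~\ref{lem:ticks} and~\eqref{eq:F}, an insertion accounts for $O(1)$ ticks
in expectation, and a deletion for $O(\beta^2\log n)$.
\end{proof}

If we discard the nodes that lie on no remembered trace, the structure uses
$n\log^{O(1)}n$ space.

\section{Convex layers in three dimensions}\label{sec:layers}

The convex layers of a point set are obtained by repeatedly deleting all vertices
of the convex hull. In space, Chan's structure computes them in $O(n\log^4n)$
time~\cite{Chan20}. With the structure of Wang~\cite{Wang26}, the deletions alone
are bounded by $O(n\log^3n\log\log n)$.

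\begin{theorem}
The convex layers of $n$ points in general position in $\mathbb R^3$ can be
computed in expected time $O(n\log^2n\,\pll)$.
\end{theorem}

\begin{proof}
Use Theorem~\ref{thm:main} with $\beta=2$. A query depends on $q$ only through the
signs of $O(\log n\log\log n)$ affine functions of $q$. Consider a ray that starts
on or below the envelope. One query decides whether a given point of the ray is
still on or below it. By parametric search~\cite{Meg83}, we can thus find where the
ray leaves this region, and the plane through which it leaves, in
$O((\log n\log\log n)^2)$ time.

Store the dual planes of the points in one structure and their negatives in
another. The faces of the two diagrams correspond to the vertices of the lower
and the upper hull. Starting at a corner of $D$, we traverse both diagrams with
one ray shooting query per edge. We then delete the vertices found from both
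structures, and repeat. All layers together need $O(n)$ ray shooting queries and
$O(n)$ updates.
\end{proof}

\section{Concluding remarks}

We have shown that a power diagram with arbitrary hidden sites, or equivalently a
convex hull in three dimensions, can be searched in optimal time while sites are
inserted and deleted in nearly $\log n$ and $\log^2n$ time, respectively. The
saving comes from two facts. Certificates can be chosen so that no predictable
site carries many of them, and the work of locating a site can be preserved while
the site is hidden.

Our bounds fall short of the $O(\log n)$ update time known for convex hulls in the
plane~\cite{BJ02}. The remaining logarithmic factor has a specific cause: an
evicted site may go on guarding others, so a deleted site can be a guard in every
level. Our update bounds are also randomized and amortized. Finally, thinning uses
no geometry, but the floors and the bound (K2) rely on the sites being planes. We
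leave open whether the same bounds hold for all abstract Voronoi diagrams.

\end{document}
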